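# What one dense exponential random graph reveals: estimability, efficiency and the normalizing constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which dense exponential random graph models (ERGMs) built from subgraph densities can be estimated from one observed graph. Give each subgraph in the model the vector (number of edges, number of two-stars, number of triangles). If these vectors are linearly independent, maximum pseudolikelihood is $\sqrt n$-consistent and maximum likelihood is consistent at every parameter value, whatever the signs or the phase. Otherwise the model has no consistent estimator. For every ferromagnetic model we also compute the normalizing constant up to a factor $1+o(1)$. Away from phase transitions we expand it to all orders, classify the models up to contiguity, and find the limit laws of both estimators.

## 1. Introduction

### The model

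Let $X=(X_e)$ be the edge indicators of a graph on $[n]$, and let $N=\binom n2$. Small graphs $F,A$ have no isolated vertices, and $v(A),e(A)$ count their vertices and edges. For edge weights $x$, let $\tau_F(x)$ be the average of $\prod_{ab\in F}x_{\varphi(a)\varphi(b)}$ over injections $\varphi:V(F)\to[n]$.

Fix distinct nonempty graphs $F_1,\dots,F_k$ and put $e_i=e(F_i)$. The dense ERGM is
$$
P_\beta(X)=\frac{\exp H(X)}{Z_n(\beta)},\qquad H=\beta\cdot T,\qquad T=N\big(\tau_{F_1}(X),\dots,\tau_{F_k}(X)\big).
$$
The parameter is *ferromagnetic* if $\beta_i\ge0$ whenever $e_i\ge2$. Let $\hat\beta$ be the maximum likelihood estimator (MLE). Let $\tilde\beta$ be the maximum pseudolikelihood estimator (MPLE), which maximizes
$$\mathrm{PL}(b)=\sum_e\log P_b(X_e\mid X_f,\ f\ne e).$$

### Previous results

Chatterjee and Diaconis [CDi] found $\log Z_n$ up to $o(n^2)$, and Chatterjee and Dembo [CDe] obtained a power saving in the error. Ferromagnetic models resemble Erdős–Rényi graphs [BBS, CDi], which suggests that only one parameter can be estimated.

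Mukherjee and Xu [MX] showed that both parameters of the ferromagnetic two-star model can nevertheless be estimated at rate $\sqrt n$. They used a Gaussian representation special to that model, and left the consistency of the MPLE open.

Mukherjee, Sen and Wu [MSW] proved that the MPLE of the edge–triangle model is consistent, at rate $n$, when the triangle coefficient is sufficiently negative. They found it ill-conditioned in a ferromagnetic regime, and everywhere for the edge–three-star model. They list limit laws, three-parameter models and higher-order interactions as open problems. Liu, Liu and Lu [LLL] showed that in subcritical regimes the Fisher information is a rank-one matrix of order $n^2$ plus $O(n)$.

Limit laws for edge and subgraph counts are known away from criticality [FLSZ, W, LLL], and in critical regimes [LSSX, MZ]. Ding and Fang [DF] proposed approximating ERGMs by two-stars and triangles. The function $\Psi$ below appears in Miao and Zhao [MZ] as a finite-size correction to the critical drift of the edge density.

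### New results

Let $s_A(F)$ be the number of edge subsets of $F$ that form a copy of $A$. Write $\wedge$ for the two-star, and define the *signature*
$$s(F)=\big(s_{K_2}(F),\,s_\wedge(F),\,s_{K_3}(F)\big)\in\mathbb R^3 .$$

**Theorem 1 (estimability).**

(a) *Suppose $s(F_1),\dots,s(F_k)$ are linearly independent. Then, uniformly for $\beta$ in any compact subset of $\mathbb R^k$, the Fisher information is at least $cn\,\mathrm{Id}$, both estimators exist and are unique with probability tending to one, and*
$$\tilde\beta-\beta=O_P(n^{-1/2}),\qquad \hat\beta-\beta=O_P\big(\sqrt{\log n/n}\big).$$

(b) *Suppose they are linearly dependent. Then every nonempty open set of ferromagnetic parameters contains two distinct points whose laws are mutually contiguous. No estimator is consistent on such a set.*

So the edge–triangle, edge–three-star and edge–two-star–triangle models are estimable everywhere. The edge–two-star–three-star and edge–triangle–$K_4$ models are not estimable, and neither is any model with $k\ge4$.

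The finer results need some notation. Put $I(x)=x\log x+(1-x)\log(1-x)$. For a graphon $W$ let
$$h_\beta(W)=\sum_i\beta_i\,t(F_i,W),\qquad L_\beta(W)=h_\beta(W)-\int I(W),$$
where $t$ is homomorphism density. We identify numbers with constant graphons. For $p\in(0,1)$ and $\sigma^2=p(1-p)$, set
$$
a_A(\beta,p)=\sigma^{e(A)}\sum_i\beta_i\,s_A(F_i)\,p^{e_i-e(A)},\qquad
\Phi(x)=\frac12\sum_i\beta_i\sum_{z\in V(F_i)}x^{\deg z}\,p^{e_i-\deg z},
$$
$$
\theta=a_\wedge,\qquad \eta=a_{K_3},\qquad \lambda=2a_\wedge+2a_{2K_2}=\sigma^2h_\beta''(p),
$$
where $2K_2$ is two disjoint edges. Finally let
$$\Psi(\theta,\eta)=-\tfrac12\log(1-\theta)-\tfrac12\theta+\tfrac34\eta^2 .$$

Call $\beta$ *stable* if every graphon maximizing $L_\beta$ is a constant $p$, and for each such $p$ we have $\theta<1$ and $\Phi-I$ is maximized on $[0,1]$ only at $p$. Call $\beta$ *regular* if, in addition, the maximizer is unique and $\lambda<1$. Every ferromagnetic parameter is stable, and almost every one is regular (Lemma 8).

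**Theorem 2 (normalizing constant).**

(a) *Let $\beta$ be regular. For $b$ near $\beta$, let $p=p(b)$ be the solution of $L_b'(p)=0$ near the maximizer of $L_\beta$. There are analytic functions $C_j$ such that, for every $q$ and uniformly in a neighbourhood of $\beta$,*
$$\log Z_n(b)=NL_b(p)+n\Psi(\theta,\eta)+\sum_{j=0}^{q-1}C_j(b)\,n^{-j}+O(n^{-q}).$$

(b) *Let $\beta$ be stable and let $p_*$ be a maximizer. Let $Z_{n,m}$ be the contribution to $Z_n$ of graphs with $m$ edges, and put $p=m/N$. There is an analytic function $R$ such that, uniformly for $(b,p)$ near $(\beta,p_*)$,*
$$Z_{n,m}(b)=\binom Nm\exp\Big(Nh_b(p)+n\Psi(\theta,\eta)+R(b,p)+o(1)\Big).$$
*For $b$ close enough to $\beta$, the values of $m$ not covered by these neighbourhoods contribute a fraction $O(e^{-cn^2})$ of $Z_n(b)$.*

Here $\theta,\eta$ are evaluated at $(b,p)$. The proof computes each $C_j$, and hence $R$, from a finite triangular linear system and one integration.

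Summing (b) over $m$ gives $Z_n$ up to $1+o(1)$ for every ferromagnetic model, including critical and coexistence points. In particular, at a first-order transition any phase that does not maximize $\Psi$ has exponentially small probability.

**Theorem 3 (three numbers).** *Two regular ERGMs, possibly built from different subgraphs, are mutually contiguous if they have the same $(p,\theta,\eta)$. Otherwise their total variation distance is $1-O(e^{-cn})$.*

For the last result fix a regular $\beta$ with maximizer $p$. Let $\mathcal V=\{v\in\mathbb R^k:a_{K_2}(v,p)=0\}$, and put
$$\mathcal I_1=\frac1{2(1-\theta)^2},\qquad \mathcal I_2=\frac32,\qquad \omega_1=2(1-\theta),\qquad\omega_2=3 .$$
Let $Y_j\sim N(0,\mathcal I_j)$, $j=1,2$, be independent. With $\alpha_1(v)=a_\wedge(v,p)$ and $\alpha_2(v)=a_{K_3}(v,p)$, set
$$Q_j(v)=\alpha_j(v)Y_j-\tfrac12\mathcal I_j\,\alpha_j(v)^2 .$$

**Theorem 4 (limit laws).** *Suppose $k\ge2$, the signatures are independent and $\beta$ is regular. The model is locally asymptotically normal, with rate $\sqrt n$ along $\mathcal V$ and rate $n$ in a transverse direction. Jointly,*
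$$\sqrt n(\hat\beta-\beta)\Rightarrow\operatorname*{argmax}_{\mathcal V}\,(Q_1+Q_2),\qquad
\sqrt n(\tilde\beta-\beta)\Rightarrow\operatorname*{argmax}_{\mathcal V}\,(\omega_1Q_1+\omega_2Q_2).$$

So the rate $\sqrt n$ in Theorem 1 is optimal.

- If $k=3$, then $\alpha_1,\alpha_2$ are coordinates on $\mathcal V$, and the two limits coincide. Thus **pseudolikelihood is asymptotically efficient**.
- If $k=2$, let $v$ span $\mathcal V$ and put $J_j=\mathcal I_j\alpha_j(v)^2$. The ratio of the MPLE variance to the MLE variance is $(\sum J_j)(\sum\omega_j^2J_j)/(\sum\omega_jJ_j)^2$. It exceeds $1$ in the ferromagnetic edge–triangle model.

Theorems 2–4 say nothing about phases with nonconstant maximizers. We also do not know whether the logarithm in Theorem 1(a) is needed at nonregular parameters.

**Borrowed ideas.** We use Chatterjee's method for conditionally centred sums [C1, C2] and Janson's centred subgraph counts [J]. We resample the edges at a vertex, as in [BNN, MZ]. The use of loop equations followed by interpolation comes from random matrix theory; see [BG].

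## 2. Estimation at every parameter

This section proves Theorem 1(a). Constants depend only on the $F_i$ and on a bound for $|\beta|$, and $n$ is large.

### 2.1 Local functions

Let $\partial_e\phi(X)=\phi(X\cup e)-\phi(X\setminus e)$. For a set $S$ of vertex pairs, write $\partial_S=\prod_{e\in S}\partial_e$ and $X_S=\prod_{e\in S}X_e$, and let $V(S)$ be its set of endpoints. Counting injections gives
$$|\partial_ST|\le Cn^{2-|V(S)|}.\tag{1}$$
Put $\Delta_e=\partial_eT$, $\pi_e=P(X_e=1\mid X_f,f\ne e)$ and $\zeta_e=X_e-\pi_e$. Since $\pi_e$ is the logistic function of $\beta\cdot\Delta_e$, we have $c\le\pi_e\le1-c$.

For $V\subset[n]$, call $\phi$ *$V$-local* if
$$|\partial_Q\phi|\le Cn^{-|V(Q)\setminus V|}\qquad\text{whenever }0\le|Q|\le3 .$$
This property is preserved by sums, by products, and by freezing coordinates. It is also preserved by composition with smooth functions: extend $\phi$ multilinearly in the coordinates $Q$ and integrate the chain rule.

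If each $\phi_l$ is $(V\cup\{l\})$-local, then $n^{-1}\sum_l\phi_l$ is $V$-local. Indeed, only boundedly many $l$ lie in $V(Q)$, and each of them loses one factor of $n$.

By (1), the functions $X_e,\Delta_e,\pi_e$ are $e$-local.

For $1\le|S|\le3$ define
$$M_S=(-1)^{|S\setminus X|}\exp\big(H(X\cup S)-H(X)\big).$$
Adding the edges of $S$ one at a time shows that $M_S$ is $V(S)$-local. Summing over the coordinates in $S$ gives, for every $\phi$,
$$E[\phi M_S]=E[X_S\,\partial_S\phi].\tag{2}$$
In particular $EM_S=0$ and $|EM_SM_{S'}|\le Cn^{-|V(S)\setminus V(S')|}$. For fixed $S'$, the last bound sums to $O(1)$ over $S$. So for any collection $\mathcal S$ of such sets,
$$E\Big(\sum_{S\in\mathcal S}M_S\Big)^2\le C|\mathcal S|.\tag{3}$$

Since $X_S\partial_SX_F=\mathbf 1\{S\subset F\}X_F$, we also have the Euler identity
$$\sum_{S\cong A}X_S\,\partial_S(v\cdot T)=Ny_A(v),\qquad y_A(v):=\sum_iv_i\,s_A(F_i)\,\tau_{F_i}(X).\tag{4}$$

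The graph $X$ stochastically dominates $G(n,c)$. So each $\tau_{F_i}(X)$ is bounded below by a positive constant, both in expectation and with probability tending to one. Let $A$ range over $K_2,\wedge,K_3$. Independence of the signatures then gives, for all $v$,
$$\max_A|Ey_A(v)|\ge c|v|,\qquad \max_A|y_A(v)|\ge c|v|.\tag{5}$$
The second bound holds for all $v$ simultaneously, with probability tending to one.

### 2.2 Maximum likelihood

By (2) and (4), $\operatorname{Cov}(v\cdot T,\sum_{S\cong A}M_S)=NEy_A(v)$. Cauchy–Schwarz, (3) and (5) give
$$\operatorname{Var}(v\cdot T)\ge cN^2n^{-3}|v|^2\ge c'n|v|^2 .$$
Thus $\nabla^2\log Z_n\ge cn\,\mathrm{Id}$. For $|b-\beta|\le1$ it follows that
$$E_\beta\sqrt{\frac{P_b(X)}{P_\beta(X)}}=\frac{Z_n((b+\beta)/2)}{\sqrt{Z_n(b)Z_n(\beta)}}\le e^{-cn|b-\beta|^2}.$$

Cover the sphere $|b-\beta|=C_*\sqrt{\log n/n}$ by an $n^{-2}$-net with $O(n^{2k})$ points. The log likelihood is $O(n^2)$-Lipschitz. For large $C_*$, Markov's inequality and a union bound show that, with probability tending to one, it is smaller on the whole sphere than at $\beta$. Strict concavity now proves the claims about $\hat\beta$.

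### 2.3 A self-normalized bound

The Hessian of $\mathrm{PL}$ can have eigenvalues of different orders and random eigenvectors. The next lemma measures a score in the corresponding random norm.

**Lemma 5.** *Let $G_e\in\mathbb R^k$ be $e$-local and not depend on $X_e$. Then*
$$\sup_{v\ne0}\frac{\big|\sum_e\zeta_e\,v\cdot G_e\big|^2}{\sum_e(v\cdot G_e)^2+n|v|^2}=O_P(1).$$

*Proof.* Put
$$\Gamma=\sum_eG_eG_e^{\mathsf T},\qquad B=(\Gamma+n\,\mathrm{Id})^{-1},\qquad \Xi_{ef}=G_e^{\mathsf T}BG_f .$$
The supremum equals $\sum_{e,f}\zeta_e\zeta_f\Xi_{ef}$. We bound its expectation. The diagonal terms contribute at most $\sum_e\Xi_{ee}=\operatorname{tr}(B\Gamma)\le k$.

Fix $e\ne f$, let $J=J_{ef}=n^{2-|e\cup f|}$, and condition on all other edges. The conditional law of $(X_e,X_f)$ is within $O(J)$ of a product law, and $\zeta_e,\zeta_f$ are within $O(J)$ of the centred coordinates of that law. Hence
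$$\big|E[\zeta_e\zeta_f\Xi_{ef}\mid\text{rest}]\big|\le|\partial_e\partial_f\Xi_{ef}|+CJ\max|\Xi_{ef}|,\tag{6}$$
where the maximum is over the four values of $(X_e,X_f)$.

The matrix $\Gamma/n^2$ is $\emptyset$-local, so $\partial_e\Gamma=O(1)$ and $\partial_e\partial_f\Gamma=O(J)$. Since $\|B\|\le1/n$, the four values of $B$ are comparable as quadratic forms.

Fix $B$ at the actual configuration. Measure vectors by $|B^{1/2}\,\cdot\,|$ and differences of $B$ by $\|B^{-1/2}\cdot B^{-1/2}\|$. In these norms:

- all values of $G_e,G_f$ are $O(\alpha)$, where $\alpha^2=\Xi_{ee}+\Xi_{ff}+J^2/n$;
- $\partial_fG_e$ and $\partial_eG_f$ are $O(Jn^{-1/2})$;
- by the resolvent identity, $\partial_eB,\partial_fB=O(n^{-1})$ and $\partial_e\partial_fB=O(J/n+n^{-2})=O(J)$.

By the product rule and $J\ge n^{-2}$, the right side of (6) is at most
$$C\big(J^2/n+Jn^{-3/2}\alpha+J\alpha^2\big)\le C'\big(J^2/n+J\Xi_{ee}+J\Xi_{ff}\big).$$
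Finally $\sum_fJ_{ef}=O(1)$ and $\sum_{e\ne f}J_{ef}^2=O(n)$, so the sum over $e\neq f$ is $O(1)$. ∎

### 2.4 Pseudolikelihood

**Lemma 6.** *Let $\|v\|_X^2=\sum_e(v\cdot\Delta_e)^2$. If the signatures are independent, then $\sup_{|v|=1}\sqrt n/\|v\|_X=O_P(1)$.*

*Proof.* By (5), it suffices to prove, simultaneously for all unit vectors $v$, that
$$|y_A(v)|\le O_P(n^{-1/2})\,(\|v\|_X+1),\qquad A=K_2,\wedge,K_3.\tag{7}$$

*Edges.* By (4), $N|y_{K_2}(v)|=|\sum_eX_e\,v\cdot\Delta_e|\le\sqrt N\|v\|_X$.

*Two-stars.* Write $e\sim f$ if the two pairs share exactly one vertex. Let
$$G_f=\frac1n\sum_{e\sim f}X_e\Delta_e,\qquad \widetilde G_f=\frac{G_f(X\setminus f)}{1-\pi_f}.$$
Both are $f$-local. Since $M_f=\zeta_f/(1-\pi_f)$ and $M_fX_f=X_f$, we have $X_f\partial_fG_f=M_fG_f-\zeta_f\widetilde G_f$. Summing over $f$ and using (4),
$$(n-1)\,y_\wedge(v)=\frac1n\sum_eX_e\,(v\cdot\Delta_e)\sum_{f\sim e}M_f-\sum_f\zeta_f\,v\cdot\widetilde G_f .$$

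By (3) and Cauchy–Schwarz, the first term is at most $O_P(\sqrt n)\|v\|_X$ in absolute value. Also $G_f(X\setminus f)=G_f+O(1/n)$, so Cauchy–Schwarz gives $\sum_f(v\cdot\widetilde G_f)^2\le C(\|v\|_X^2+1)$. By Lemma 5, the second term is at most $O_P(1)(\|v\|_X+\sqrt n)$. This proves (7) for $\wedge$.

*Triangles.* For a two-star $S$, let $\bar S$ be the pair that closes it to a triangle. Put
$$\phi_S=X_{\bar S}\Delta_{\bar S},\qquad D_S=\phi_SM_S-X_S\partial_S\phi_S .$$
The function $D_S$ is $V(S)$-local. By (2),
$$E[D_{S'}\cdot D_S]=E\big[X_S\{\partial_S(D_{S'}\cdot\phi_S)-D_{S'}\cdot\partial_S\phi_S\}\big].$$

Expand by the product rule at the configuration $X\supset S$. Each surviving term has either both differences on $D_{S'}$, or one difference on $D_{S'}$ and at least one on $\phi_S$. A difference on $\phi_S$ gains a factor $1/n$, because each edge of $S$ contains the centre of $S$, which is not in $\bar S$. So every term is $O(n^{-|V(S)\setminus V(S')|})$.

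It follows that $\sum_SD_S=O_P(n^{3/2})$. By (4),
$$3Ny_{K_3}(v)=\sum_eX_e\,(v\cdot\Delta_e)\sum_{S:\bar S=e}M_S+O_P(n^{3/2}).$$
By (3) and Cauchy–Schwarz, the sum is at most $O_P(n^{3/2})\|v\|_X$. This proves (7). ∎

*Proof of Theorem 1(a).* The MLE was treated in §2.2. For $|v|\le1$, Taylor's formula and Lemmas 5 and 6 give
$$\mathrm{PL}(\beta+v)-\mathrm{PL}(\beta)\le\sum_e\zeta_e\,v\cdot\Delta_e-c\|v\|_X^2\le O_P(1)\|v\|_X-c\|v\|_X^2 .$$
By Lemma 6, the right side is negative on the sphere $|v|=C_*/\sqrt n$, with probability as close to one as desired if $C_*$ is large. Lemma 6 also gives strict concavity of $\mathrm{PL}$ with probability tending to one. So the unique maximizer lies inside that sphere. ∎

We will also need the following form of Chatterjee's concentration inequality [C2]. It does not use independence of the signatures.

**Lemma 7.** *Let $S$ be a set of pairs. For $e\in S$, let $g_e$ be uniformly bounded functions of the edges outside $S$. Then*
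$$P\Big(\Big|\sum_{e\in S}g_e\zeta_e\Big|>t\Big)\le2e^{-ct^2/|S|}\qquad(0\le t\le|S|).$$

*Proof.* Call the sum $f$. Locality of the $\pi_e$ gives $|\partial_ef|\le C$ for $e\in S$. For $|s|\le1$,
$$|E[fe^{sf}]|=\Big|\sum_{e\in S}E\big[g_e\pi_e(1-\pi_e)\,\partial_ee^{sf}\big]\Big|\le C|S|\,|s|\,Ee^{sf}.$$
So $Ee^{sf}\le e^{C|S|s^2}$, and Chernoff's bound applies. ∎

## 3. A priori estimates at regular parameters

We use two results of Chatterjee and Diaconis [CDi, Theorems 3.2 and 4.1].

**(CD1)** For every $\beta$ and $\varepsilon>0$, the graph $X$ is within cut distance $\varepsilon$ of the set of maximizers of $L_\beta$, with probability $1-O(e^{-cn^2})$.

**(CD2)** If $\beta$ is ferromagnetic, every maximizer is constant.

They work with homomorphism densities, which changes $H$ by $O(n)$ and does not affect (CD1). Replacing $\beta$ by $b$ changes $H$ by $O(|b-\beta|n^2)$. So (CD1), with the maximizers of $L_\beta$, also holds under $P_b$, uniformly for $b$ in a neighbourhood of $\beta$ that depends on $\varepsilon$.

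Constant maximizers lie in $(0,1)$ and are finite in number, because $L_\beta$ is analytic there and $I'$ is infinite at the endpoints. We may enlarge the list of graphs $F_i$ at any time by giving the new graphs coefficient zero.

**Lemma 8.** *Every ferromagnetic parameter is stable, and almost every one is regular.*

*Proof.* By (CD2) the maximizers are constants. Let $p$ be one. The AM–GM inequality gives $x^dp^{e-d}-p^e\le(d/e)(x^e-p^e)$, strictly if $x\ne p$ and $0<d<e$. Summing over vertices gives
$$\Phi(x)-\Phi(p)\le h_\beta(x)-h_\beta(p).$$
This is strict for $x\ne p$ unless $h_\beta$ is linear, in which case $L_\beta$ is strictly concave. So $\Phi-I$ is maximized only at $p$. Moreover $L_\beta''(p)\le0$ gives $\lambda\le1$, and hence $\theta\le\lambda/2\le1/2$.

Now vary $\beta_1$ alone. The function $\max_xL_\beta(x)$ is convex in $\beta_1$, and $p^{e_1}$ is a subgradient for every maximizer $p$. So the maximizer is unique for all but countably many $\beta_1$. The equation $L_\beta'(x)=0$ has the form $\beta_1=f(x)$ with $f$ analytic and nonconstant. A solution is degenerate only if $f'(x)=0$, which excludes countably many more values of $\beta_1$. ∎

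### 3.1 Centred variables

Let $\beta$ be regular with maximizer $p_0$. Let $(b,p)$ be near $(\beta,p_0)$ and satisfy $L_b'(p)=0$. Put
$$\xi_e=\frac{X_e-p}{\sigma},\qquad\text{so that}\qquad \xi_e^2=1+\gamma\xi_e,\quad\gamma=\frac{1-2p}{\sigma}.$$
From now on $\tau_A$ means $\tau_A(\xi)$, with $\tau_\emptyset=1$, and $a_A=a_A(b,p)$.

Substituting $X=p+\sigma\xi$ gives the exact identity $H=Nh_b(p)+N\sum_{A\ne\emptyset}a_A\tau_A$. Because $h_b'(p)=I'(p)$, the term $A=K_2$ is the log density of $G(n,p)$ up to a constant. Therefore
$$P_b\propto e^{U}\,G(n,p),\qquad Z_n(b)=e^{NL_b(p)}\,E_{G(n,p)}e^{U},\qquad U=N\sum_{e(A)\ge2}a_A\tau_A.\tag{8}$$

Let $u_e^A=N\,\partial\tau_A/\partial\xi_e$ and $u_e=\sum_{e(A)\ge2}a_Au_e^A$. Then
$$E[\xi_e\mid\text{rest}]=\psi(u_e),\qquad\psi(u)=u+O(u^2).$$
Here $\psi$ is the derivative of the cumulant generating function $\Lambda$ of $\xi_e$ under $G(n,p)$. Its Taylor coefficients are polynomials in $\gamma$.

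A *piece* is a graph $B=A-f$ rooted at the two endpoints of the deleted edge $f$. Its roots are nonadjacent, and none of its other vertices is isolated. Let $t_B(i,j)$ be the average of the product of $\xi$ over the edges of $B$, taken over injections that send the roots to $i,j$. Then
$$u_{ij}^A=\frac12\sum_{f\in A}\big(t_{A-f}(i,j)+t_{A-f}(j,i)\big).\tag{9}$$

We say *with overwhelming probability* for probability $1-O(n^{-q})$ for every $q$.

**Proposition 9.** *The following hold uniformly for such $(b,p)$ in a neighbourhood of $(\beta,p_0)$.*

(i) *For each fixed $A$ with $e(A)\ge2$, $\max_e|u_e^A|\le C_An^{-1/4}$ with overwhelming probability.*

(ii) *For each fixed $A$, $|E\tau_A|\le C_An^{-v(A)/8}$.*

### 3.2 Proof of Proposition 9

View $\xi$ as a symmetric matrix with zero diagonal. For a matrix $w$ let $\|w\|_\square=n^{-2}\max_{x,y\in[-1,1]^n}|x^{\mathsf T}wy|$. Put
$$\kappa=\|\xi\|_\square,\qquad d_i=\frac1n\sum_l\xi_{il},\qquad c_{ij}=\frac1n\sum_l\xi_{il}\xi_{jl},\qquad\delta=\max_{i\ne j}\big(|d_i|+|c_{ij}|\big).$$

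Dropping injectivity changes $t_B$ by $O(1/n)$. If $B$ has an edge avoiding the roots, summing first over its endpoints gives $t_B=O(\kappa+1/n)$. Otherwise $t_B$ is, up to $O(1/n)$, a monomial in $d_i,d_j,c_{ij}$ whose degree is the number of non-root vertices. So $u_e^A=O(\delta+\kappa+1/n)$, and
$$u_{ij}=\theta(d_i+d_j)+3\eta c_{ij}+O(\delta^2+\kappa+1/n).\tag{10}$$
For (i) it suffices to show that $\kappa+\delta=O(n^{-1/4})$ with overwhelming probability.

**Step 1: $\kappa$ and $\delta$ are small.** Fix $i\ne j$. Condition on the graph induced on $[n]\setminus\{i,j\}$, and suppose its centred matrix has $\|\cdot\|_\square\le\varepsilon$. This holds whenever $\kappa\le\varepsilon$.

Embeddings that use both $i$ and $j$ contribute $O(1)$ to $U$. Those that use exactly one of them contribute $O(\varepsilon n+1)$, except for stars centred at that vertex. Hence
$$U=\text{const}+n\big[g(x_1)+g(x_2)+O(\varepsilon)\big]+O(1),$$
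where $x_1,x_2$ are the edge densities at $i,j$, and
$$g(x)=\frac12\sum_{r\ge2}a_{K_{1,r}}\Big(\frac{x-p}\sigma\Big)^r=\Phi(x)-\Phi(p)-I'(p)(x-p).$$
The last equality uses $\Phi'(p)=h_b'(p)=I'(p)$.

Let $\nu$ be the empirical law of the pairs $(X_{il},X_{jl})$, and let $\mathrm{MI}(\nu)\ge0$ be its mutual information. By (8) and Stirling's formula, the conditional probability of $\nu$ is proportional to
$$\exp\Big(n\Big[\sum_{r=1,2}\big\{(\Phi-I)(x_r)-(\Phi-I)(p)\big\}-\mathrm{MI}(\nu)+O(\varepsilon)+o(1)\Big]\Big).$$
The main term is continuous in $(\nu,b,p)$. At $(\beta,p_0)$, stability says that it is maximized only at $\nu=\mathrm{Ber}(p_0)^{\otimes2}$.

So for any $\varepsilon'>0$ there are $\varepsilon\le\varepsilon'$ and a neighbourhood of $(\beta,p_0)$ on which $P(\kappa\le\varepsilon,\ \delta>\varepsilon')=O(e^{-cn})$. After shrinking the neighbourhood, (CD1) gives $\kappa,\delta\le\varepsilon'$ with overwhelming probability. We take $\varepsilon'$ small relative to the constants in the next two steps.

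**Step 2: the rate for $\kappa$.** Let $w_{ij}=\psi(u_{ij})$ with zero diagonal, and let $r=\xi-w$. Thus $r_e=\zeta_e/\sigma$. By Step 1, $\|w\|_\infty\le C\varepsilon'$.

Lemma 7, with union bounds over sign vectors and over $i\neq j$, gives with overwhelming probability
$$\|r\|_\square\le Cn^{-1/2},\qquad\Big|\frac1n\sum_lr_{il}\Big|+\Big|\frac1n\sum_lr_{il}\xi_{jl}\Big|\le n^{-1/4}.\tag{11}$$
The rest of the proof of (i) is deterministic.

Write $\|w\|_2^2=n^{-2}\sum_{i,j}w_{ij}^2$. Let $B$ be a piece with at least two edges. Gluing two copies of $B$ at the roots gives a simple graph $B'$ with at least four edges. Replacing $\xi$ by $w$ one edge at a time,
$$\|t_B\|_2^2=t(B',\xi)+O(1/n)=t(B',w)+O(n^{-1/2})\le C\|w\|_\infty^2\|w\|_2^2+O(n^{-1/2}).$$
The last step applies Cauchy–Schwarz to two edges and bounds the others by $\|w\|_\infty$.

For pieces with one edge, replacing $\xi$ by $w$ costs $O(\|r\|_\square^{1/2})$ in $\|\cdot\|_2$. These pieces then contribute to $u$ the matrix
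$$(\mathcal Lw)_{ij}=\theta(\bar w_i+\bar w_j)+(\lambda-2\theta)\bar w,$$
where $\bar w_i$ is a row mean and $\bar w$ is the overall mean. Since $u=w+O(w^2)$, we obtain
$$\|w-\mathcal Lw\|_2\le C\varepsilon'\|w\|_2+O(n^{-1/4}).$$

On symmetric matrices $\mathcal L$ is self-adjoint with eigenvalues $0,\theta,\lambda$, all bounded away from $1$. So $\|w\|_2=O(n^{-1/4})$, and $\kappa\le\|w\|_2+\|r\|_\square=O(n^{-1/4})$.

**Step 3: the rate for $\delta$.** By (10), for $i\neq l$,
$$w_{il}=\theta(d_i+d_l)+3\eta c_{il}+O(\delta^2+n^{-1/4}).$$
The averages over $l$ of $d_l$, $c_{il}$, $d_l\xi_{jl}$ and $c_{il}\xi_{jl}$ are all $O(\kappa)$. So (11) gives
$$d_i=\theta d_i+O(\delta^2+n^{-1/4}),\qquad c_{ij}=\theta d_id_j+O(\delta^2+n^{-1/4}).$$
Thus $\delta\le C(\delta^2+n^{-1/4})$. Since $\delta\le\varepsilon'$, we get $\delta=O(n^{-1/4})$. This proves (i).

**Step 4: proof of (ii).** By symmetry $E\tau_A=E\xi_S$, where $S$ is a fixed copy of $A$ and $\xi_S=\prod_{e\in S}\xi_e$. Condition on the edges outside $S$ and write
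$$U=\text{const}+\sum_{\emptyset\ne Q\subset S}g_Q\,\xi_Q .$$
If $|Q|\ge2$, then $|g_Q|\le Cn^{2-|V(Q)|}$. Also $g_{\{e\}}=u_e+O(1/n)$. So by (i), with overwhelming probability all $|g_Q|\le Cn^{-|V(Q)|/8}$.

The conditional law has density proportional to $\prod_Q\big(1+(e^{g_Q\xi_Q}-1)\big)$ with respect to the product law, and the normalizing constant is $1+o(1)$. Expand this product and integrate it against $\xi_S$. A term vanishes unless its sets $Q$ cover $S$, and every such term is $O(n^{-v(A)/8})$. ∎

## 4. Proof of Theorem 2(a)

### 4.1 Multiplying pieces

Consider the average of $t_{B_1}(i,j)\cdots t_{B_\ell}(i,j)$ over $i\ne j$. Group the embeddings by their *pattern*, the partition of the non-root vertices according to their images. The *defect* of a pattern is the number of non-root vertices minus the number of blocks.

Reduce multiple edges by $\xi^2=1+\gamma\xi$ and delete isolated vertices. The average becomes a finite linear combination of the $\tau_A$, with three properties.

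- **(G1)** A pattern of defect $d$ has weight $n^{-d}(1+O(1/n))$. The weight is a ratio of falling factorials, hence a rational function of $1/n$.
- **(G2)** The pattern of defect zero gives the union of the pieces glued at the roots.
- **(G3)** A pattern of defect one produces $\tau_\emptyset$ only if there are exactly two non-root vertices in all, and they have the same neighbours. The coefficient of $\tau_\emptyset$ is then the weight of the pattern.

For (G3), note that the edges at a non-root vertex that is identified with no other vertex are never doubled, so they survive the reduction.

### 4.2 The loop equations

**Proposition 10.** *In the setting of Proposition 9, for each nonempty $A$, $E\tau_A$ has a uniform asymptotic expansion in powers of $1/n$ with no constant term. The coefficients are polynomials in $\gamma$, the $a_{A'}$, $(1-\theta)^{-1}$ and $(1-\lambda)^{-1}$. The coefficient $\mu_A$ of $1/n$ satisfies*
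$$\mu_\wedge=\frac\theta{1-\theta},\qquad\mu_{K_3}=3\eta,\qquad\mu_A=0\quad\text{if }v(A)\ge4 .$$

*Proof.* Choose an edge $f$ in each $A$. Conditioning on all edges except the image of $f$ gives
$$E\tau_A=E\,\operatorname*{avg}_{i\ne j}\;t_{A-f}(i,j)\,\psi(u_{ij}).$$

Fix $q\ge2$. By Proposition 9(i), replacing $\psi$ by its Taylor polynomial of degree $4q$ costs $O(n^{-q})$. Insert (9) and multiply out as in §4.1. By Proposition 9(ii), discarding graphs with more than $8q$ vertices costs $O(n^{-q})$.

The vector $\mathsf y=(E\tau_A)_{2\le v(A)\le8q}$ therefore satisfies a finite system
$$\mathsf y=\mathsf M(1/n)\,\mathsf y+\mathsf g(1/n)+O(n^{-q}).\tag{12}$$
Here $\mathsf g$ collects the coefficients of $\tau_\emptyset$. The entries of $\mathsf M$ and $\mathsf g$ are analytic in $1/n$ near $0$ and polynomial in $\gamma$ and the $a_{A'}$. Also $\mathsf g(0)=0$.

By (G2), $\mathsf M(0)$ describes deleting $f$ and attaching one or more nonempty pieces at its endpoints. This never decreases $e(A)$. It never decreases $v(A)$ either, as the following three cases show. They also identify the terms that leave both numbers unchanged.

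1. Neither endpoint of $f$ is a leaf. Then $v(A)$ increases.
2. Exactly one endpoint is a leaf. At most one vertex is lost and at least one is added. Both numbers are unchanged only when a single pendant edge is attached at the other endpoint. This returns $A$, with coefficient $\theta$.
3. Both endpoints are leaves. The isolated edge $f$ is replaced by a nonempty graph. Both numbers are unchanged only when that graph is a single edge. This returns $A$, with total coefficient $2\theta+2a_{2K_2}=\lambda$.

So, with graphs ordered by $e(A)+v(A)$, the matrix $\mathrm{Id}-\mathsf M(0)$ is triangular with diagonal entries in $\{1,1-\theta,1-\lambda\}$. Solving (12) gives the expansion.

The first coefficients satisfy $\mu=\mathsf M(0)\mu+\mathsf g'(0)$. By (G3),
$$\mathsf g_\wedge'(0)=\theta,\qquad \mathsf g'_{K_3}(0)=3\eta,\qquad \mathsf g_A'(0)=0\quad\text{if }v(A)\ge4 .$$
The equations with $v(A)\ge4$ form a closed, invertible, homogeneous system, so those $\mu_A$ vanish. Cases 1 and 2 then give $\mu_{K_3}=3\eta$ and $\mu_\wedge=\theta\mu_\wedge+\theta$. ∎

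### 4.3 Interpolation

For $0\le t\le1$, let $E_t$ denote expectation under the law proportional to $e^{tU}G(n,p)$. This is the ERGM with
$$h(W)=t\,h_b(W)+(1-t)\,I'(p)\int W .$$
It has $p$ as a critical point, and its coefficients are $ta_A$ for $e(A)\ge2$.

At $(b,p)=(\beta,p_0)$ it is a convex combination of two regular models with the same maximizer. Such a combination is regular, since for fixed $p$ the quantities $L,\Phi,\theta,\lambda$ are affine in the parameter. By compactness of $[0,1]$, Proposition 10 holds uniformly in $t$ and in $b$ near $\beta$.

By (8),
$$\log Z_n(b)=NL_b(p)+N\sum_{e(A)\ge2}a_A\int_0^1E_t\tau_A\,dt .$$
Inserting the expansions proves Theorem 2(a). The coefficient of $n$ in the second term is
$$\frac12\int_0^1\Big(\frac{t\theta^2}{1-t\theta}+3t\eta^2\Big)dt=\Psi(\theta,\eta).\qquad∎$$

## 5. Proofs of the remaining results

### 5.1 Contiguity: Theorems 3 and 1(b)

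Let $b_s=(1-s)b_0+sb_1$, $0\le s\le1$, be a segment on which the expansion of Theorem 2(a) holds with constant $(p,\theta,\eta)$. Since $L_b(p)$ is affine in $b$,
$$\sum_XP_{b_0}(X)^{1-s}P_{b_1}(X)^s=\frac{Z_n(b_s)}{Z_n(b_0)^{1-s}Z_n(b_1)^s}\longrightarrow e^{f(s)},$$
where $f(s)=C_0(b_s)-(1-s)C_0(b_0)-sC_0(b_1)$. This function is continuous and vanishes at $0$ and $1$.

For any event $\mathcal A_n$, Hölder's inequality bounds the sum by $P_{b_0}(\mathcal A_n)^{1-s}+P_{b_1}(\mathcal A_n^c)^s$. If $P_{b_0}(\mathcal A_n)\to0$, then letting $n\to\infty$ and $s\uparrow1$ gives $P_{b_1}(\mathcal A_n)\to0$. By symmetry the two laws are mutually contiguous.

*Proof of Theorem 3.* If the maximizers differ, apply (CD1) to the edge density. If they agree, the segment joining the two parameters consists of regular points, as in §4.3. When $(\theta,\eta)$ also agree, the preceding argument applies. Otherwise strict convexity of $\Psi$ makes the sum above $O(e^{-cn})$ at $s=1/2$, and that sum bounds one minus the total variation distance. ∎

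*Proof of Theorem 1(b).* By Lemma 8, the open set contains a regular point $\beta$. Let $p$ be its maximizer. Choose $v\ne0$ with $\sum_iv_i\,p^{e_i}s(F_i)=0$. Then $a_{K_2}(v,p)=a_\wedge(v,p)=a_{K_3}(v,p)=0$. So $(p,\theta,\eta)$ is constant along $\beta+tv$ for small $|t|$, and these laws are mutually contiguous. ∎

### 5.2 Fluctuations of centred counts

Let $b$ be near a regular point and let $p=p(b)$. Let $z=(z_A)$ be small and supported on a fixed finite set of nonempty graphs. Write $z_0=z_{K_2}$.

Adding $N\sum z_A\tau_A$ to $H$ gives, up to a constant, a nearby ERGM in an enlarged family. At $x=p+\sigma y$ its scalar function is
$$L_b(p)-\tfrac12(1-\lambda)y^2+O(y^3)+\sum_Az_A\,y^{e(A)} .$$
Its critical point is $y=z_0/(1-\lambda)+O(|z_0||z|)$. At $y=0$ its two-star and triangle coefficients are $\theta+z_\wedge$ and $\eta+z_{K_3}$. Theorem 2(a) therefore gives
$$
\begin{aligned}
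\log E\exp\Big(N\sum_Az_A\tau_A\Big)={}&\frac{Nz_0^2}{2(1-\lambda)}+n\mu_0z_0+n\big[\Psi(\theta+z_\wedge,\eta+z_{K_3})-\Psi(\theta,\eta)\big]\\
&+O\big(|z|(1+n|z_0|)^2+n^{-1}\big).
\end{aligned}\tag{13}
$$
Here $\mu_0$ is $\sigma/(1-\lambda)$ times the derivative in $p$ of $\Psi(a_\wedge(b,p),a_{K_3}(b,p))$.

Three consequences follow, uniformly in $b$.

- **(F1)** $E\tau_A^2=O(n^{-2})$ for each nonempty $A$. Take $z_A=\pm1/n$.
- **(F2)** $N\tau_A=O_P(1)$ if $v(A)\ge4$. Take $z_A$ to be a small constant of either sign.
- **(F3)** The variables
$$Y_{0,n}=\frac Nn\tau_{K_2}-\mu_0,\quad Y_{1,n}=\frac1{\sqrt n}\Big(N\tau_\wedge-\frac{n\theta}{2(1-\theta)}\Big),\quad Y_{2,n}=\frac1{\sqrt n}\Big(N\tau_{K_3}-\frac{3n\eta}2\Big)$$
converge to independent centred normals with variances $\frac1{2(1-\lambda)},\mathcal I_1,\mathcal I_2$. Take $(z_0,z_\wedge,z_{K_3})=(s_0/n,\,s_1/\sqrt n,\,s_2/\sqrt n)$.

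### 5.3 Proof of Theorem 2(b)

The last assertion of the theorem follows from (CD1). For the main assertion, we add a penalty that makes the model regular without changing $Z_{n,m}$. With $p=m/N$ and $\bar X=|X|/N$, let
$$H^\flat=b\cdot T-NL_b'(p)(\bar X-p)-N(\bar X-p)^2 .$$
Then $Z_{n,m}(b)=Z^\flat\,P^\flat(|X|=m)$. We have
$$\bar X^2=\frac{(n-2)(n-3)\,\tau_{2K_2}(X)+4(n-2)\,\tau_\wedge(X)+2\,\tau_{K_2}(X)}{n(n-1)}.$$
So $H^\flat$ is, up to a constant, an ERGM whose parameter is analytic in $(b,p,1/n)$.

At $(\beta,p_*,0)$ this parameter is regular. Indeed, the penalty makes $p_*$ the only maximizer, leaves $\Phi$ and $\theta$ unchanged, and lowers $\lambda\le1$ by $2\sigma^2$.

The scalar function of $H^\flat$ is
$$L_b(x)-L_b'(p)(x-p)-(x-p)^2-x(1-x)/N,$$
with critical point $p_n=p+O(n^{-2})$. Theorem 2(a) gives
$$\log Z^\flat=NL_b(p)+n\Psi(\theta,\eta)+R_1(b,p)+O(1/n)\tag{14}$$
with $R_1$ analytic.

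It remains to prove a local limit theorem. Define $\sigma,\xi,u$ for the model $P^\flat$, centred at $p_n$, and let $P_j=P^\flat(|X|=j)$. Adding one edge shows that
$$P_{j+1}=E^\flat[\rho;\,|X|=j],\qquad \rho=\frac{p_n}{(1-p_n)(|X|+1)}\sum_e(1-X_e)\,e^{u_e/\sigma}.$$
When $\big||X|-m\big|\le n$, we have $|\rho-1|\le C\mathcal E$, where
$$\mathcal E=\frac1n+\big|\operatorname{avg}_eu_e\big|+\big|\operatorname{avg}_e\xi_eu_e\big|+\operatorname{avg}_eu_e^2 .$$

Each of the three averages is a bounded linear combination of $\tau_A$ with $A$ nonempty, plus $O(1/n)$. This follows from (9), from §4.1, and from the identity $\sum_e\xi_eu_e^A=e(A)N\tau_A$. So (F1) gives $E^\flat\mathcal E^2=O(n^{-2})$.

For $\varepsilon\le1$ and $|j-m|\le\varepsilon n$, telescoping and Cauchy–Schwarz now give
$$|P_j-P_m|\le\frac Cn\,P^\flat\Big(\big||X|-m\big|\le\varepsilon n\Big)^{1/2}.\tag{15}$$

By (F3), $(|X|-m)/n$ is asymptotically normal, with mean and positive variance analytic in $(b,p)$. So the right side of (15) is at most $(C\sqrt\varepsilon+o(1))/n$. Average (15) over $j$, let $n\to\infty$, and then let $\varepsilon\downarrow0$. This shows that $nP_m$ is, uniformly, within $o(1)$ of the limiting normal density at $0$. That density is positive and analytic in $(b,p)$.

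Combining this with (14) and $\binom Nm\sim e^{-NI(p)}/\sqrt{2\pi Np(1-p)}$ proves the theorem. ∎

### 5.4 Proof of Theorem 4

Choose $v_0$ with $a_{K_2}(v_0,p)=1$. For fixed $s\in\mathbb R$ and $v\in\mathcal V$, put
$$b=\beta+\frac{s\,v_0}n+\frac v{\sqrt n},\qquad z_A=a_A(b-\beta,p).$$
Then $z_0=s/n$ and $\sqrt n\,z_A\to a_A(v,p)$. In this subsection $\xi,u,r$ refer to the true parameter $\beta$. Let $Q_{j,n}$ be $Q_j$ with $Y_{j,n}$ in place of $Y_j$.

**Likelihood.** The log likelihood ratio is $N\sum z_A\tau_A$ minus the left side of (13). By (F2) and (F3),
$$\log\frac{P_b(X)}{P_\beta(X)}=sY_{0,n}-\frac{s^2}{4(1-\lambda)}+Q_{1,n}(v)+Q_{2,n}(v)+o_P(1).\tag{16}$$
The quadratic form is nondegenerate, because independence of the signatures makes $(\alpha_1,\alpha_2)$ injective on $\mathcal V$. This is local asymptotic normality.

**Pseudolikelihood.** Let $\ell\ge2$, and let $A_1,\dots,A_\ell$ each have at least two edges. We claim that
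$$\sum_eu_e^{A_1}\cdots u_e^{A_\ell}=O_P(1),\tag{17}$$
with two exceptions:
$$\sum_e(u_e^\wedge)^2=2N\tau_\wedge+n+O_P(1),\qquad\sum_e(u_e^{K_3})^2=\frac{9n}2+O_P(1).\tag{18}$$

To see this, expand as in §4.1.

- Patterns of defect at least two contribute $O(1)$.
- Patterns of defect one contribute $O_P(1)$ by (F1), apart from their constant terms. By (G3), these occur only in the two cases of (18), where they equal $2N/(n-2)$ and $9N/(n-2)$.
- The pattern of defect zero has at least four vertices, unless it consists of two pendant edges at the same root. That case gives the term $2N\tau_\wedge$, and (F2) handles all others.

Now expand $\psi$ to degree $8$. By Proposition 9(i), the remainder contributes $O_P(1)$ after summing over $e$. Using $\sum_e\xi_eu_e^A=e(A)N\tau_A$ together with (17), (18) and (F2), we get
$$
\sum_eu_e^A\,r_e=\sum_eu_e^A\big(\xi_e-\psi(u_e)\big)=O_P(1)+
\begin{cases}
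2(1-\theta)\sqrt n\,Y_{1,n},&A=\wedge,\\
3\sqrt n\,Y_{2,n},&A=K_3,\\
0,&v(A)\ge4 .
\end{cases}\tag{19}
$$

Moving from $\beta$ to $b$ changes the field $u_e$ by $\rho_e=s/n+\sum_{e(A)\ge2}z_Au_e^A$. Since $\max_e(|u_e|+|\rho_e|)=o_P(1)$ and $\Lambda''(0)=1$,
$$
\begin{aligned}
\mathrm{PL}(b)-\mathrm{PL}(\beta)&=\sum_e\big[\rho_e\xi_e-\Lambda(u_e+\rho_e)+\Lambda(u_e)\big]\\
&=\sum_e\rho_er_e-\big(\tfrac12+o_P(1)\big)\sum_e\rho_e^2 .
\end{aligned}
$$

By (9) and (F1), $\sum_eu_e^A=O_P(n)$ when $e(A)\ge2$. With (17), (18) and (F3), this gives
$$\sum_e\rho_e^2=\frac{s^2}2+\frac{\alpha_1(v)^2}{1-\theta}+\frac92\,\alpha_2(v)^2+o_P(1).$$
Using (19), we conclude that
$$\mathrm{PL}(b)-\mathrm{PL}(\beta)=\frac sn\sum_er_e-\frac{s^2}4+\omega_1Q_{1,n}(v)+\omega_2Q_{2,n}(v)+o_P(1),\tag{20}$$
where $n^{-1}\sum_er_e=O_P(1)$ by Lemma 7.

**Maximizers.** We use the convexity lemma of Hjort and Pollard [HP]. Suppose concave random functions equal, pointwise up to $o_P(1)$, a fixed negative definite quadratic form plus a linear form with tight coefficients. Then their maximizers differ by $o_P(1)$ from those of the quadratic approximations.

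Apply this to (16) and (20) as functions of $(s,v)$. Since $\sqrt n(b-\beta)=v+s\,v_0/\sqrt n$, the theorem follows from (F3). ∎

**Remark (other normalizations).** The parameters of [MX] differ from ours by linear maps that converge to an invertible limit. The uniformity in Theorem 1(a) therefore shows that the MPLE in their model is $\sqrt n$-consistent, which answers their question.

Theorem 1 also holds with homomorphism densities in place of $\tau_F$. For (a), bound (1) is unchanged and (4) acquires a harmless error $O(n|v|)$. For (b), the change is an $O(1/n)$ perturbation in an enlarged family, and by (13) such a perturbation preserves contiguity near regular points.
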